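\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SLE}{SLE}

\begin{document}

\title{The opening move of random-turn Hex\\ and the infrared bound for planar percolation}
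\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every sufficiently large board, the optimal first move in random-turn Hex is exactly the central cell, or either of the two central cells when the side length is even. We also prove the infrared bound for site percolation on the triangular lattice, in a sharp form: we determine the Fourier transform of the two-point function up to constants, at every momentum and uniformly up to the critical point. Both results come from bounds of optimal order on all discrete derivatives of connection probabilities.
\end{abstract}

\section{Introduction}

Smirnov's proof of Cardy's formula \cite{Smi} has led to a detailed description of critical site percolation on the triangular lattice at large scales, including its arm exponents \cite{LSW,SW} and its full scaling limit \cite{CN}. Quantities attached to individual sites have scaling limits as well. Garban, Pete, and Schramm \cite{GPS} proved this for the counting measure on pivotal sites, whose limit was identified as a Minkowski content by Holden, Li, and Sun \cite{HLS}. Camia \cite{Cam} and Camia and Feng \cite{CF} obtained conformally covariant limits for connection probabilities and for the probability of being pivotal.

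Such a limit theorem determines a function on the lattice up to a factor $1+o(1)$. It does not tell us how the function changes from one site to the next. At scale $N$ these changes should have relative size $N^{-1}$, or $N^{-2}$ near a maximum, so they are lost in the error term. For some spin systems reflection positivity gives information at this precision \cite{FSS,ADC}, but that tool is not available for the connection probabilities of percolation.

We show that connection probabilities are smooth at the scale of the lattice: every discrete derivative gains a full inverse power of the macroscopic scale. We use this to answer two questions which the scaling limit leaves open.
\begin{enumerate}
\item Which cell of a large Hex board is most likely to be pivotal? By a theorem of Peres, Schramm, Sheffield, and Wilson \cite{PSSW}, this cell is the best opening in random-turn Hex.
\item Does planar percolation satisfy the infrared bound?
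\end{enumerate}

\subsection{The first move in random-turn Hex}

Let $\T=\Z+e^{i\pi/3}\Z$ be the triangular lattice. We identify its sites with the cells of the dual hexagonal tiling. Under $\P_p$, the sites are independently black with probability $p$ and white otherwise. The critical value is $1/2$, and we write $\P=\P_{1/2}$.

The Hex board of size $N$ and its center are
\[
\cB_N=\{s+te^{i\pi/3}: s,t\in\{1,\dots,N\}\},\qquad c_N=\tfrac{N+1}{2}(1+e^{i\pi/3}).
\]
A \textbf{\emph{central cell}} is a site at minimal Euclidean distance from $c_N$. For odd $N$ the only central cell is $c_N$. For even $N$ there are two, and they lie on the short diagonal of the board. We let $o_N$ denote a central cell.

Two players color the cells of $\cB_N$ one at a time. Black wins if a black path joins the sides $\{s=1\}$ and $\{s=N\}$, and White wins otherwise. In \textbf{\emph{random-turn Hex}}, a fair coin decides before each move who makes it. A cell is \textbf{\emph{pivotal}} for a coloring of the board if changing its color changes the winner. Set
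\[
I_N(x)=\P[x\text{ is pivotal}],\qquad x\in\cB_N .
\]
It is shown in \cite[Sections 2 and 3]{PSSW} that a first move $x$ is optimal, for either player, if and only if $x$ maximizes $I_N$. Define the quadratic form
\[
q(s+te^{i\pi/3})=21(s+t)^2+2(s-t)^2,\qquad s,t\in\R.
\]

\begin{theorem}\label{thm:hex}
There exists $N_0$ such that for all $N\ge N_0$, the optimal first moves in random-turn Hex on $\cB_N$ are precisely the central cells. Moreover, there is a constant $\lambda>0$ such that for any cells $x_N$ with $|x_N-c_N|=o(N)$,
\begin{equation}\label{eq:expansion}
\frac{I_N(x_N)}{I_N(o_N)}=1-(\lambda+o(1))\,\frac{q(x_N-c_N)-q(o_N-c_N)}{N^2}.
\end{equation}
\end{theorem}

The closest earlier statement is in \cite[Figure 4]{PSSW}. There a plot, based on an SLE calculation of Schramm and Wilson, places the best first move near the center. The same figure indicates that symmetry alone does not decide the question, since on a disk-shaped board the best move is near the boundary. The continuum function relevant here is the two-curve Green's function computed by Zhan \cite{Zhan}. Convergence to this function can locate the best move only up to $o(N)$ cells. By \eqref{eq:expansion}, finding the cell itself requires comparing probabilities whose ratio is $1+O(N^{-2})$.

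Our proof uses compactness, so it gives no value for $N_0$ and says nothing about small boards.

\subsection{The two-point function in momentum space}

Let $\|x\|$ be the graph distance from $0$ to $x$ in $\T$, and let $\Lambda_r=\{x:\|x\|\le r\}$ and $\p\Lambda_r=\{x:\|x\|=r\}$. We write $\lr$ for connection by a black path. Let $\alpha_1(n)=\P[\p\Lambda_1\lr\p\Lambda_n]$ be the critical one-arm probability. For $p<1/2$, the \textbf{\emph{correlation length}} $L(p)$ is the least $n\ge1$ such that a $\P_p$-coloring of $\cB_n$ is a win for Black with probability at most $1/8$. We set $L(1/2)=\infty$.

The \textbf{\emph{two-point function}} is $\tau_p(x)=\P_p[0\lr x]$. For $p<1/2$ it is summable, and we define
\[
\wh\tau_p(\xi)=\sum_{x\in\T}\tau_p(x)e^{i\xi\cdot x}.
\]
By periodicity it is enough to consider $\xi$ in the Brillouin zone, that is, the Voronoi cell of the origin in the reciprocal lattice.

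\begin{theorem}\label{thm:IR}
There are constants $0<c<C<\infty$ such that for all $p\in[1/4,1/2)$ and all $\xi$ in the Brillouin zone,
\[
c\,\ell^2\alpha_1(\ell)^2\le\wh\tau_p(\xi)\le C\,\ell^2\alpha_1(\ell)^2,
\qquad\text{where }\ \ell=\big\lceil\min\{L(p),|\xi|^{-1}\}\big\rceil .
\]
In particular, the infrared bound $\wh\tau_p(\xi)\le C'|\xi|^{-2}$ holds uniformly in $p<1/2$.
\end{theorem}

By \cite{LSW}, the two bounds are $\ell^{43/24+o(1)}$. Thus the exponent $\eta=5/24$ also governs the two-point function in momentum space. The infrared bound was established for reflection positive spin systems in \cite{FSS}, and for high-dimensional percolation by the lace expansion in \cite{HS,FH}. We know of no earlier proof for a planar percolation model. The known estimates on $\tau_p(x)$ \cite{Kes,Nol} do not suffice, because $\sum_x\tau_p(x)$ diverges as $p\uparrow1/2$ and the bound depends on cancellations. These are provided by the next theorem. For a neighbor $e$ of the origin, let $\nabla_ef(x)=f(x+e)-f(x)$.

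\begin{theorem}\label{thm:gradient}
For each $k\ge1$ there is a constant $C_k$ such that for all $p\in[1/4,1/2]$, all $x\ne0$, and all neighbors $e_1,\dots,e_k$ of the origin,
\[
|\nabla_{e_1}\cdots\nabla_{e_k}\tau_p(x)|\le C_k\,\frac{\tau_p(x)}{\min\{\|x\|,L(p)\}^{k}}.
\]
\end{theorem}

All three theorems rest on Proposition~\ref{prop:smooth}, whose proof has two steps. First we show that if the hole of an annulus is moved by a small fraction of its size, then the law of all connections between the boundary sites changes little in total variation. This uses the factorization theorem of Schramm and Smirnov \cite{SS} and comes with no rate. Next we note that a marked site can be moved by moving the hole of any one of the annuli around it. A finite difference of order $m$ can therefore be distributed over $m$ disjoint annuli, and by independence the $m$ small factors multiply. We take $m$ logarithmic in the scale, which turns the qualitative statement into derivative bounds of optimal order.

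\section{Preliminaries}\label{sec:pre}

This section collects the known results that we use. Background can be found in \cite{Nol,SS,GPS}.

\subsection{Basic notations}

We extend $\|\cdot\|$ to the norm on $\C$ whose unit ball is the convex hull of $\p\Lambda_1$, and we write $B(z,t)$ for the closed balls of this norm. We set $\Lambda_r(x)=x+\Lambda_r$ and $\p\Lambda_r(x)=x+\p\Lambda_r$. Lattice radii are rounded to integers when necessary.

Let $T_bf(x)=f(x+b)$, so that $\nabla_e=T_e-1$. The symbol $\nabla^k$ stands for any product $\nabla_{e_1}\cdots\nabla_{e_k}$. The \textbf{\emph{mass}} of a finite linear combination $\sum_b a_bT_b$ is $\sum_b|a_b|$, and its \textbf{\emph{range}} is $\max\{\|b\|:a_b\neq0\}$. Under products, mass is submultiplicative and range is subadditive.

We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Unless stated otherwise $p\in[1/4,1/2]$, and constants never depend on $p$.

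\subsection{Arm events}

For $0\le r<R$, an \textbf{\emph{arm}} in $\Lambda_R\setminus\Lambda_r$ is a monochromatic path in this annulus from $\p\Lambda_{r+1}$ to $\p\Lambda_R$. For $j=1,4,6$, let $\alpha^p_j(r,R)$ be the $\P_p$-probability of, respectively, a black arm, four disjoint arms of alternating colors, and six disjoint arms not all of one color. We write $\alpha_j^p(R)=\alpha_j^p(0,R)$, and we omit $p$ when $p=1/2$. By planar duality, two black arms lying in different black clusters of the annulus are separated by two disjoint white arms.

The following facts are from \cite{Kes,LSW,SW,Nol}.
\begin{itemize}
\item[(A1)] The Russo--Seymour--Welsh (RSW) estimates hold for both colors at scales up to $L(p)$, and $\alpha_j^p(r,R)\asymp\alpha_j(r,R)$ for $R\le L(p)$.
\item[(A2)] Let $a_1=5/48$, $a_4=5/4$, and $a_6=35/12$. For each $\delta>0$ and $1\le r<R$,
\[
(r/R)^{a_j+\delta}\lesssim\alpha_j(r,R)\lesssim(r/R)^{a_j-\delta}.
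\]
For $j=1,4$ we also have $\alpha_j(R)\asymp\alpha_j(r)\alpha_j(r,R)$.
\item[(A3)] At $p=1/2$, a half-annulus with radii $1\le r<R$ is crossed by a black and a white arm with probability $O(r/R)$, and by three disjoint arms with probability $O((r/R)^2)$.
\item[(A4)] There is $c>0$ such that $\P_p[\p\Lambda_{L(p)}\lr\p\Lambda_n]\lesssim e^{-cn/L(p)}$ for $p<1/2$ and $n\ge L(p)$.
\end{itemize}
By (A1) and (A2), there is a constant $D\ge1$ such that
\begin{equation}\label{eq:doubling}
\alpha_j^p(r)\le D\,\alpha_j^p(2r)\qquad\text{for } j=1,4\text{ and } 2\le 2r\le L(p).
\end{equation}

\subsection{Quad crossings and black paths}

A \textbf{\emph{quad}} is a homeomorphism from $[0,1]^2$ onto a subset of $\C$, and quads carry the uniform metric. A coloring of $\delta\T$ crosses a quad if the union of the black cells contains a connected compact subset of the quad which meets its left and right sides. Schramm and Smirnov \cite{SS} identify a coloring with the set of quads that it crosses. This set is a point of a compact metrizable space $\cH$, whose elements are closed sets of quads.
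\begin{itemize}
\item[(Q1)] Suppose $S_n\to S$ in $\cH$. Then every $Q\in S$ is a limit of quads $Q_n\in S_n$, and every subsequential limit of quads $Q_n\in S_n$ belongs to $S$. This follows from the definition of $\cH$ and its topology in \cite[Section 1.3]{SS}.
\item[(Q2)] Suppose $\delta_n\to0$ and $\delta_nL(p_n)\ge1$, and suppose that $\P_{p_n}$-percolation on $\delta_n\T$ converges in law to a measure $\mu$ on $\cH$. Let $\Sigma$ be a simple closed polygon. Then every Borel subset of $\cH$ agrees, up to a $\mu$-null set, with an event in the $\sigma$-field generated by the crossings of quads disjoint from $\Sigma$. This is the factorization theorem \cite[Theorem 1.19]{SS}. Its hypotheses \cite[Assumptions 1.1]{SS} hold by (A1) and (A2).
\item[(Q3)] For each $\theta>0$ there is a compact set $\cK$ of curves, for the uniform metric modulo parametrization, with the following property. For all $\delta\le1$ and $p\le1/2$, with probability at least $1-\theta$ every self-avoiding black path of $\delta\T$ in $B(0,2)$ belongs to $\cK$. For $p=1/2$ this is the theorem of Aizenman and Burchard \cite{AB}, and the case $p<1/2$ follows by monotonicity.
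\end{itemize}

\subsection{The two interfaces of the board and their faces}\label{subsec:faces}

In this subsection $p=1/2$. Let
\[
z_N(x)=e^{-i\pi/6}\,\frac{x-c_N}{N+1}.
\]
Then $z_N(\cB_N)$ is the set of rescaled sites inside the open lozenge $\Omega$ with vertices $\pm\sqrt3/2$ and $\pm i/2$. Surround the board by black cells along Black's sides and by white cells along White's sides. The four corners are then joined in pairs by two interfaces $\gamma_N^1,\gamma_N^2$, and a cell is pivotal exactly when it is adjacent to both.

Let $\cA_N(x,r)$ be the event that both interfaces reach the square $x+[-r,r]^2$. On this event, follow the interfaces from all four corners until they first reach the square. The unexplored component containing the square has four boundary arcs of alternating colors, and is called the \textbf{\emph{face}} $\Theta_N(x,r)$. Given the face, the coloring inside it is critical percolation, and its two interfaces are the remaining parts of $\gamma^1_N$ and $\gamma^2_N$. We identify faces that differ by exchanging the colors.

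Fix a compact set $K\subset\Omega$. The next two statements hold for $z_N(x),z_N(x')\in K$ and $10<r\le \eps_KN$, where $\eps_K>0$ and the implicit constants depend only on $K$.
\begin{itemize}
\item[(F1)] $I_N(x)\asymp\alpha_4(N)$ and $\P[\cA_N(x,r)]\asymp\alpha_4(r,N)$. This is a consequence of arm separation \cite{Kes,Nol}.
\item[(F2)] The law of $\Theta_N(x,r)-x$ given $\cA_N(x,r)$ and the law of $\Theta_N(x',r)-x'$ given $\cA_N(x',r)$ are at total variation distance $O((r/N)^c)$, for an absolute constant $c>0$. This is \cite[Proposition 3.6]{GPS}.
\end{itemize}

The rescaled interfaces converge in law to a pair of curves $(\gamma^1,\gamma^2)$ in $\overline\Omega$. Given the way they pair the corners, they form a $2$-$\SLE_6$: conditionally on either curve, the other is a chordal $\SLE_6$ in the remaining domain. See \cite{CN}, \cite[Sections 1.2, 2.3, and 4]{HLS}, and \cite{Kar}. Let $\psi:\D\to\Omega$ be conformal, and let $w_1,\dots,w_4$ be the preimages of the corners.
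\begin{itemize}
\item[(F3)] There is a constant $C>0$ such that for every $z=\psi(w)\in\Omega$,
\[
\lim_{\eps\to0}\eps^{-5/4}\,\P\big[\dist(z,\gamma^j)<\eps\text{ for }j=1,2\big]
=C\,\frac{(1-|w|^2)^{3/4}}{|\psi'(w)|^{5/4}\prod_{l=1}^4|w-w_l|}.
\]
\end{itemize}
This is \cite[Theorem 1.1]{Zhan} with $\kappa=6$, summed over the two pairings. To see this, suppose the curves join $a_1$ to $b_1$ and $a_2$ to $b_2$, and let $\phi:\Omega\to\D$ be conformal with $\phi(z)=0$. Zhan's limit is a function of the cross-ratio times
\[
|\phi'(z)|^{5/4}\,|\phi(a_1)-\phi(a_2)|^{2/3}\,|\phi(b_1)-\phi(b_2)|^{2/3}\prod_{j=1,2}|\phi(a_j)-\phi(b_j)|^{1/3}.
\]
Now $|\phi'(z)|^{-1}=|\psi'(w)|(1-|w|^2)$, and the distance between $\phi(\psi(w_l))$ and $\phi(\psi(w_m))$ is $(1-|w|^2)|w_l-w_m|/(|w-w_l||w-w_m|)$. This gives (F3).

\section{Smoothness of connection probabilities}\label{sec:smooth}

In this section we bound the discrete derivatives of any quantity that depends on the surroundings of a marked site only through connectivity. We first reduce the bound to a continuity statement, Lemma~\ref{lem:shift}, and then prove that lemma.

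For $r\ge0$ and $R\ge r+2$, call the sites of $\p\Lambda_{r+1}$ \emph{inner terminals} and the sites of $\p\Lambda_R$ \emph{outer terminals}. An \textbf{\emph{$(r,R)$-pattern}} is a subset of the terminals, which we call black, together with a partition of this subset into classes. A class is \textbf{\emph{crossing}} if it contains both an inner and an outer terminal. Suppose $\|b\|\le R-r-2$. A coloring of $\Lambda_R\setminus\Lambda_r(b)$ defines a pattern $\Pi_{r,R}(b)$: we identify each inner terminal $u$ with the site $u+b$, and we partition the black terminals according to the black clusters of $\Lambda_R\setminus\Lambda_r(b)$. Note that the set of $(r,R)$-patterns does not depend on $b$.

An $(s,R)$-pattern $\pi$ and an $(r,s)$-pattern $\pi'$ can be glued into an $(r,R)$-pattern $\pi\circ\pi'$. To do so, we merge classes along the lattice edges between black terminals of $\p\Lambda_{s+1}$ and $\p\Lambda_s$, and then discard these two layers. We need two properties of this operation.
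\begin{enumerate}
\item If an annulus is the disjoint union of two nested annuli, then its pattern is obtained by gluing theirs. The rule is the same wherever the holes are placed.
\item The pattern $\pi\circ\pi'$ has at most as many crossing classes as $\pi'$. Indeed, each of its crossing classes is formed using a crossing class of $\pi'$, and different ones use different classes.
\end{enumerate}

\begin{definition}
Let $H$ be a function from $(0,R)$-patterns to $[-1,1]$. We call $H$ a \textbf{$1$-arm observable} if it vanishes on patterns with no crossing class, and a \textbf{$4$-arm observable} if it vanishes on patterns with fewer than two crossing classes.
\end{definition}

\begin{proposition}\label{prop:smooth}
For each $k\ge1$ there is a constant $C_k$ such that the following holds. Let $R$ be a power of $2$ with $8k\le R\le L(p)$, let $j\in\{1,4\}$, and let $H$ be a $j$-arm observable. Define $f(x)=\E_p[H(\Pi_{0,R}(x))]$ for $x\in\Lambda_{R/2}$. Then
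\[
|\nabla^kf(0)|\le C_kR^{-k}\alpha_j^p(R).
\]
\end{proposition}

Let $\nu_{r,b}$ be the law of $\Pi_{r,2r}(b)$ under $\P_p$. We write $\|\cdot\|_1$ for the $\ell^1$ norm of a signed measure on a finite set.

\begin{lemma}\label{lem:shift}
For each $\theta>0$ there exists $\eps\in(0,1/100)$ such that $\|\nu_{r,b}-\nu_{r,0}\|_1\le\theta$ whenever $p\in[1/4,1/2]$, $4\le r\le L(p)$, and $\|b\|\le\eps r$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:smooth} given Lemma~\ref{lem:shift}]
Let $\theta=2^{-k-2}/D$, with $D$ as in \eqref{eq:doubling}, and let $\eps$ be given by Lemma~\ref{lem:shift}. Write $R=2^n$ and $\alpha=\alpha_j^p(R)$. Fix $n_0$ with $2^{n_0}\ge8k/\eps$. If $n\le n_0$ the claim is trivial, since $|f|\le1$ and $\alpha$ is bounded below. So assume that $J:=n-n_0\ge1$.

\smallskip
\noindent\emph{Step 1: differences of high order.}
Set $r_i=2^{-i-1}R$. We claim that if $0\le m\le J$, $y\in\Lambda_{R/4}$, and $\|b_1\|,\dots,\|b_m\|\le\eps r_m$, then
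\begin{equation}\label{eq:product}
\Big|\prod_{i=1}^m(T_{b_i}-1)f(y)\Big|\le D(\theta D)^m\alpha .
\end{equation}
Let $y_0=y$ and $y_i=y_{i-1}+b_i$. The set $\Lambda_R\setminus\{y_m\}$ is the disjoint union of the annuli
\[
\Lambda_R\setminus\Lambda_{r_0}(y),\qquad
\Lambda_{2r_i}(y_{i-1})\setminus\Lambda_{r_i}(y_i)\quad(1\le i\le m),\qquad
\Lambda_{r_m}(y_m)\setminus\{y_m\}.
\]
Their patterns $\Pi_{\rm out},\Pi_1,\dots,\Pi_m,\Pi_{\rm in}$ are independent. The law of $\Pi_i$ is $\nu_{r_i,b_i}$, while the laws of $\Pi_{\rm out}$ and $\Pi_{\rm in}$ do not depend on $b_1,\dots,b_m$. Hence
\[
f(y+b_1+\dots+b_m)=\int\Phi\;d\bigotimes_{i=1}^m\nu_{r_i,b_i},
\]
where $\Phi(\pi_1,\dots,\pi_m)=\E_p[H(\Pi_{\rm out}\circ\pi_1\circ\dots\circ\pi_m\circ\Pi_{\rm in})]$. The same formula, with the same $\Phi$, holds when some of the $b_i$ are replaced by $0$. Expanding the product, we get
\[
\prod_{i=1}^m(T_{b_i}-1)f(y)=\int\Phi\;d\bigotimes_{i=1}^m(\nu_{r_i,b_i}-\nu_{r_i,0}).
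\]
By the second property of gluing, the integrand defining $\Phi$ vanishes unless the $j$-arm event occurs in the innermost annulus. Therefore $|\Phi|\le\alpha_j^p(r_m)\le D^{m+1}\alpha$ by \eqref{eq:doubling}. The product of signed measures has norm at most $\theta^m$, which proves \eqref{eq:product}.

\smallskip
\noindent\emph{Step 2: from differences to derivatives.}
We use a dyadic decomposition of the kind found in the proofs of the Jackson and Marchaud inequalities of approximation theory (see \cite{DL}), with an order that depends on the scale. For $0\le l\le J$, let $U_l$ be the average of $T_b$ over $b\in\{s+te^{i\pi/3}:s,t\in\{0,\dots,2^l-1\}\}$. Define
\[
A_l=U_l^k,\qquad m_l=J-l,\qquad W_l=(1-A_l)^{m_l},\qquad K_l=1-W_l .
\]
The operator $A_l$ is an average of shifts, and its range is at most $k2^{l+1}\le\eps2^{l+n_0-1}=\eps r_{m_l}$. Averaging \eqref{eq:product} over $b_1,\dots,b_{m_l}$ gives
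\begin{equation}\label{eq:W}
|W_lf(y)|\le D(\theta D)^{m_l}\alpha\qquad\text{for }y\in\Lambda_{R/4}.
\end{equation}

Each $\nabla_eU_l$ has mass at most $4\cdot2^{-l}$, so $\nabla^kA_l$ has mass at most $4^k2^{-lk}$. Since $K_l=\sum_{i=1}^{m_l}(-1)^{i+1}\binom{m_l}{i}A_l^i$, it follows that
\begin{equation}\label{eq:K}
\nabla^kK_l\text{ has mass at most }2^{m_l}4^k2^{-lk}.
\end{equation}
The range of $\nabla^kK_l$ is at most $k+m_lk2^{l+1}\le 2k2^J\le R/4$.

We have $K_0=1$ because $A_0=1$, and $K_J=0$ because $m_J=0$. Also $K_l-K_{l+1}=K_lW_{l+1}-K_{l+1}W_l$. Thus
\[
\nabla^kf(0)=\sum_{l=0}^{J-1}\Big((\nabla^kK_l)W_{l+1}f(0)-(\nabla^kK_{l+1})W_lf(0)\Big).
\]
By \eqref{eq:W} and \eqref{eq:K}, each of the two terms with index $l$ is at most
\[
2^{m_l}4^k2^{-lk}\,D(\theta D)^{m_l-1}\alpha
=4^k\theta^{-1}2^{-Jk}\,(2^{k+1}\theta D)^{m_l}\,\alpha
\]
in absolute value. Since $2^{k+1}\theta D=1/2$ and $2^{-J}=2^{n_0}/R$, summing over $l$ proves the proposition.
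\end{proof}

It remains to prove Lemma~\ref{lem:shift}. The factorization theorem will tell us that two coupled colorings cross nearly the same quads. The following deterministic lemma converts this into a statement about paths. Six-arm estimates are used in a similar way in \cite[Section 2]{GPS}.

\begin{lemma}\label{lem:paths}
Let $\delta_n\to0$, and let $\omega_n,\omega_n'$ be colorings of $\delta_n\T$ which converge in $\cH$ to the same limit. Assume that for each $z\in B(0,2)$ and $t>0$ there is $s\in(0,t)$ such that, for all large $n$, the six-arm event in $B(z,t)\setminus B(z,s)$ fails for $\omega_n$. Let $\gamma_n$ be self-avoiding black paths of $\omega_n$ in $B(0,2)$, converging to a curve $\gamma$ from $x$ to $y\ne x$. Then for large $n$ there are black paths of $\omega_n'$ which stay within distance $o(1)$ of the range of $\gamma$ and whose endpoints converge to $x$ and $y$.
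\end{lemma}

\begin{proof}
Parametrize the curves by $[0,1]$ so that $\gamma_n\to\gamma$ uniformly. After restricting to a subinterval, we may assume that $\gamma$ visits $x$ only at its initial time and $y$ only at its final time.

Suppose that $\gamma(u)=\gamma(v)=z$ with $u<v$. We claim that $\gamma_n(u)$ and $\gamma_n(v)$ are joined by a black path of $\omega_n$ of diameter $o(1)$. This is clear if $\gamma$ is constant on $[u,v]$. Otherwise, take any $t$ so small that $x$, $y$, and some point of $\gamma([u,v])$ lie outside $B(z,2t)$, and let $s$ be as in the assumption. For large $n$, the passages of $\gamma_n$ through $B(z,t)$ at times $u$ and $v$ contain four disjoint black arms across $B(z,t)\setminus B(z,s)$. If the two passages were not connected in $B(z,t)$, there would be two white arms as well, which is excluded. Since $t$ is arbitrarily small, the claim follows.

Recall from the usual proof that path connected subsets of the plane are arcwise connected that loops can be erased from any curve. More precisely, there are at most countably many disjoint intervals $(u_i,v_i)$, with $\gamma(u_i)=\gamma(v_i)$, such that making $\gamma$ constant on each of them gives a curve whose range is a simple arc $\Gamma$ from $x$ to $y$. Doing this only for $i\le m$ gives curves which converge uniformly to that curve as $m\to\infty$. For fixed $m$, the claim allows us to make the corresponding shortcuts in $\gamma_n$. Letting $m\to\infty$ slowly with $n$, we obtain black paths $\widetilde\gamma_n$ of $\omega_n$ which stay within $o(1)$ of $\Gamma$ and whose endpoints converge to $x$ and $y$.

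By the Schoenflies theorem, there is a homeomorphism $h$ of the plane taking $[0,1]\times\{0\}$ to $\Gamma$. For fixed small $\eta>0$, the path $\widetilde\gamma_n$ crosses the quad $h([\eta,1-\eta]\times[-\eta,\eta])$ when $n$ is large. By (Q1) this quad belongs to the common limit, and it is therefore a limit of quads crossed by $\omega_n'$. These crossings give the required paths when we let $\eta\to0$ slowly with $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
Suppose the lemma fails for some $\theta>0$. Then there are $p_n$, $r_n\le L(p_n)$, and $b_n$ with $\|b_n\|/r_n\to0$ and $\|\nu_{r_n,b_n}-\nu_{r_n,0}\|_1>\theta$. In particular $b_n\ne0$, so $r_n\to\infty$.

Sample $\omega_n$ from $\P_{p_n}$. For a site $u$, put
\[
u'=u+b_n\quad\text{if }\|u\|\le\tfrac32r_n,\qquad\qquad u'=u\quad\text{if }\|u\|>\tfrac32r_n+\|b_n\| .
\]
The map $u\mapsto u'$ is injective. Set $\omega_n'(u')=\omega_n(u)$, and color the remaining sites of $\omega'_n$ independently with parameter $p_n$. Then $\omega_n'$ also has law $\P_{p_n}$. Let $V_n=\Lambda_{2r_n}\setminus\Lambda_{r_n}$ and $V_n'=\Lambda_{2r_n}\setminus\Lambda_{r_n}(b_n)$. Let $F_n$ be the event that the pattern of $\omega_n$ in $V_n$ differs from the pattern of $\omega_n'$ in $V_n'$. By assumption, $F_n$ has probability greater than $\theta/2$. From now on we rescale space by $1/r_n$.

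\smallskip
\noindent\emph{Step 1: the two colorings have the same limit.}
By passing to a subsequence and using the Skorokhod representation theorem, we may assume that $(\omega_n,\omega_n')\to(S,S')$ a.s.\ in $\cH\times\cH$. Both $S$ and $S'$ have the same law $\mu$. Let $\Sigma=\{z:\|z\|=3/2\}$. On each compact set outside $\Sigma$, the two colorings agree for large $n$. On each compact set inside $\Sigma$, they differ by a translation which tends to $0$. By (Q1), $S$ and $S'$ contain the same quads disjoint from $\Sigma$. By (Q2), for each Borel set $E\subset\cH$ we a.s.\ have $S\in E$ if and only if $S'\in E$. Applying this to a countable base of $\cH$ shows that $S=S'$ a.s.

\smallskip
\noindent\emph{Step 2: choice of a regular outcome.}
Let $\Sigma'=\{z:\|z\|\in\{6/5,9/5\}\}$. Fix $t\le1/20$ and let $10/r_n\le s\le t/10$. By (A1), (A2), and a union bound, the four-arm event occurs in $B(z,t)\setminus B(z,s)$ for some $z\in\Sigma'$ with probability $O(s^{-1}(s/t)^{6/5})$. Similarly, the six-arm event occurs for some $z\in B(0,2)$ with probability $O(s^{-2}(s/t)^{5/2})$. Both bounds tend to $0$ with $s$. Let $t_i=2^{-i}$ for $i\ge5$. Using also (Q3), we can choose $s_i\in(0,t_i/10)$ and a compact set of curves $\cK$ such that, for every $n$, the following hold for both $\omega_n$ and $\omega_n'$ with probability at least $1-\theta/4$.
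\begin{itemize}
\item[(i)] If $s_i\ge10/r_n$ and $z\in\Sigma'$, the four-arm event in $B(z,t_i)\setminus B(z,s_i)$ fails.
\item[(ii)] If $s_i\ge10/r_n$ and $z\in B(0,2)$, the six-arm event in $B(z,t_i)\setminus B(z,s_i)$ fails.
\item[(iii)] All self-avoiding black paths in $B(0,2)$ belong to $\cK$.
\end{itemize}
With probability at least $\theta/4$, there are infinitely many $n$ for which $F_n$ and (i)--(iii) all hold. Fix such an outcome for which $\omega_n$ and $\omega'_n$ converge to the same limit, and restrict to these $n$. The rest of the argument is deterministic.

\smallskip
\noindent\emph{Step 3: transferring a connection.}
Corresponding terminals have the same color. Hence on $F_n$ there are two black terminals which are connected in one annulus and not in the other. Passing to a subsequence, assume that they are connected by $\omega_n$ in $V_n$ and not by $\omega'_n$ in $V_n'$. The other case is identical, with the inverse of $u\mapsto u'$.

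Take a self-avoiding black path in $V_n$ between these terminals, and cut it at all of its visits to the two lattice layers closest to $\Sigma'$. If a piece avoids the band $\{7/5<\|z\|<8/5\}$, then $u\mapsto u'$ maps it to a black path of $\omega_n'$ in $V_n'$. So there must be a piece $\gamma_n$ which enters the band and has endpoints $x_n,y_n$ such that
\begin{equation}\label{eq:notconnected}
x_n'\text{ and }y_n'\text{ are not joined by a black path of }\omega'_n\text{ in }V_n'.
\end{equation}
This piece starts and ends on the two layers and stays between them. By (iii) we may assume that $\gamma_n$ converges to a curve $\gamma$ in $\{6/5\le\|z\|\le9/5\}$, with endpoints $x,y\in\Sigma'$.

The initial part of $\gamma_n$ is mapped to a black path of $\omega_n'$ in $V_n'$ which starts at $x_n'$ and leaves $B(x,1/10)$. The same holds at $y$. By (i), two black paths of $\omega_n'$ that come within $o(1)$ of a point $z\in\Sigma'$, and whose diameters stay bounded below, are connected inside $B(z,1/20)$ for large $n$. The sites of this ball belong to $V_n'$. If $x=y$, this contradicts \eqref{eq:notconnected} at once. If $x\neq y$, then by (ii) we can apply Lemma~\ref{lem:paths}. It gives black paths of $\omega_n'$ in $V_n'$ whose endpoints converge to $x$ and $y$. For large $n$ they are connected in $V_n'$ to both $x_n'$ and $y_n'$, which again contradicts \eqref{eq:notconnected}.
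\end{proof}

\section{The most pivotal cell of the board}\label{sec:hex}

We now prove Theorem~\ref{thm:hex}, so $p=1/2$ throughout this section. We find the limiting profile of $I_N$, exclude the cells near the boundary, and then use Proposition~\ref{prop:smooth} to compare cells near the center.

Let $\psi:\D\to\Omega$ be the conformal map with $\psi(0)=0$ and $\psi'(0)>0$. By symmetry it sends $\pm1$ to the acute corners and $\pm i$ to the obtuse corners. The Schwarz--Christoffel formula gives
\[
\psi'(w)=\psi'(0)(1-w^2)^{-2/3}(1+w^2)^{-1/3}.
\]
Hence the limit in (F3) is a constant multiple of the smooth function $G$ on $\Omega$ defined by
\begin{equation}\label{eq:G}
G(\psi(w))=\frac{(1-|w|^2)^{3/4}}{|1-w^2|^{1/6}\,|1+w^2|^{7/12}}.
\end{equation}

\begin{lemma}\label{lem:G}
We have $G(z)<G(0)=1$ for $z\neq0$. With $\lambda=1/(24\psi'(0)^2)$,
\[
G(e^{-i\pi/6}y)=1-\lambda q(y)+O(|y|^4)\qquad\text{as }y\to0.
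\]
\end{lemma}

\begin{proof}
Both $|1-w^2|$ and $|1+w^2|$ are at least $1-|w|^2$, and they are both equal to it only at $w=0$. Since $\frac16+\frac7{12}=\frac34$, the first claim follows. For $w=u+iv$,
\[
\log G(\psi(w))=-\tfrac34(u^2+v^2)-\tfrac5{12}(u^2-v^2)+O(|w|^4)=-\tfrac76u^2-\tfrac13v^2+O(|w|^4).
\]
If $y=s+te^{i\pi/3}$, then $e^{-i\pi/6}y=\frac{\sqrt3}2(s+t)+\frac i2(t-s)$. Since $\psi(w)=\psi'(0)w+O(|w|^3)$, we get the second claim.
\end{proof}

Let $u_N(x)=I_N(x)/I_N(o_N)$. To identify its limit, we compare a microscopic and a mesoscopic event by conditioning on a face. This is the method of \cite[Section 4]{GPS} and \cite[Section 3]{HLS}. The scaling limit of the probability of being pivotal is also treated in \cite{CF}. We include the argument in order to have the statement for the board.

\begin{lemma}\label{lem:profile}
If $z_N(x_N)\to z\in\Omega$, then $u_N(x_N)\to G(z)$.
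\end{lemma}

\begin{proof}
Fix a small $\eps>0$ and let $r=2\eps N$. Let $\cE_N(x)$ be the event that both interfaces come within Euclidean distance $\eps(N+1)$ of $x$. This event, and the event that $x$ is pivotal, are contained in $\cA_N(x,r)$. On $\cA_N(x,r)$ they are determined by the two interfaces inside the face. Write $\Theta=\Theta_N(x,r)-x$. There are thus functions $g_1,g_2$, not depending on $x$, such that
\[
\frac{I_N(x)}{\P[\cA_N(x,r)]}=\E[g_1(\Theta)\mid\cA_N(x,r)],\qquad
\frac{\P[\cE_N(x)]}{\P[\cA_N(x,r)]}=\E[g_2(\Theta)\mid\cA_N(x,r)].
\]
They satisfy $0\le g_1\lesssim\alpha_4(r)$ and $0\le g_2\le1$.

Let $x\in\{x_N,o_N\}$. By (F1) and (A2), the first expectation is $\gtrsim\alpha_4(r)$. The second is $\gtrsim1$, because $\cA_N(x,r/4)\subset\cE_N(x)$. By (F2), each expectation therefore changes by a factor $1+O(\eps^c)$ when $x_N$ is replaced by $o_N$. For large $N$ we obtain
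\[
u_N(x_N)=(1+O(\eps^c))\,\frac{\P[\cE_N(x_N)]}{\P[\cE_N(o_N)]}.
\]
By the convergence of the interfaces, all limit points of $\P[\cE_N(x_N)]$ lie between the probabilities of $\{\max_j\dist(z,\gamma^j)<\eps\}$ and $\{\max_j\dist(z,\gamma^j)\le\eps\}$. The same holds for $o_N$ with $z=0$. We conclude by letting $N\to\infty$ and then $\eps\to0$, using (F3).
\end{proof}

\begin{lemma}\label{lem:boundary}
If $x\in\cB_N$ is at distance $d$ from $\T\setminus\cB_N$, then $u_N(x)\lesssim(d/N)^{1/10}$.
\end{lemma}

\begin{proof}
Consider first a sector of angle $\vartheta\in\{\pi/3,2\pi/3\}$. We claim that for $1\le a<b$,
\begin{equation}\label{eq:sector}
\P[\text{a black and a white arm cross the sector from radius $a$ to radius $b$}]\lesssim(a/b)^{7/5}.
\end{equation}
This event says that one quad has a black crossing and that the transverse quad has none. So for fixed $M=b/a$, its probability converges as $a\to\infty$, and the limit is conformally invariant; see \cite{CN} and \cite[Section 2]{GPS}. Applying $z\mapsto z^{\pi/\vartheta}$ and (A3), we see that the limit is at most $CM^{-3/2}$. Fix $M$ with $2CM^{-3/2}\le(2M)^{-7/5}$. Then \eqref{eq:sector} follows from the independence of the parts of the sector between radii $(2M)^ia$ and $M(2M)^ia$, $i\ge0$.

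Let $\rho$ be the larger of $d$ and the distance from $x$ to the nearest corner. If $x$ is pivotal, four disjoint arms of alternating colors join it to the four sides. This forces the following events, where we omit an event if its outer radius is less than twice its inner radius.
\begin{enumerate}
\item There are four alternating arms around $x$ between radii $1$ and $d/2$.
\item Around the boundary point closest to $x$, three disjoint arms cross the half-annulus with radii $10d$ and $\rho/10$. These are the arms going to the other three sides.
\item Around the nearest corner, a black and a white arm cross the sector between radii $10\rho$ and $N/10$. These are the arms going to the two sides not containing that corner.
\end{enumerate}
The three regions are disjoint. By (A3) and \eqref{eq:sector},
\[
I_N(x)\lesssim\alpha_4(d)\,(d/\rho)^2(\rho/N)^{7/5}\le\alpha_4(d)\,(d/N)^{7/5}.
\]
On the other hand, $I_N(o_N)\asymp\alpha_4(N)\gtrsim\alpha_4(d)(d/N)^{13/10}$ by (F1) and (A2).
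\end{proof}

Next we strengthen Lemma~\ref{lem:profile} to convergence of all derivatives. For a neighbor $e$ of the origin, let $\p_e$ be the derivative in the direction $e^{-i\pi/6}e$.

\begin{proposition}\label{prop:derivatives}
If $z_N(x_N)\to z\in\Omega$, then for all $k\ge1$ and all $e_1,\dots,e_k$,
\[
N^k\,\nabla_{e_1}\cdots\nabla_{e_k}u_N(x_N)\to\p_{e_1}\cdots\p_{e_k}G(z).
\]
\end{proposition}

\begin{proof}
Let $z_N(x)$ lie in a fixed compact subset of $\Omega$. Choose a power of two $R\asymp N$ with $\Lambda_{2R}(x)\subset\cB_N$, and condition on the colors outside $\Lambda_R(x)$. Let $y\in\Lambda_{R/2}$. The cell $x+y$ is pivotal if and only if $\cB_N\setminus\{x+y\}$ contains black paths from the neighbors of $x+y$ to each of Black's sides, but no black path between these sides. This is a condition on the pattern of $\Lambda_R(x)\setminus\{x+y\}$, and the condition does not depend on $y$. It requires two crossing classes, so its indicator is a $4$-arm observable. We apply Proposition~\ref{prop:smooth}, average over the outside colors, and divide by $I_N(o_N)\asymp\alpha_4(R)$. This gives
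\begin{equation}\label{eq:usmooth}
|\nabla^{k+1}u_N(x)|\lesssim N^{-k-1}.
\end{equation}

Fix a small $h>0$ and let $M=\lfloor hN\rfloor$. Since $T_{Me}-1=\sum_{a=0}^{M-1}T_{ae}\nabla_e$, the bound \eqref{eq:usmooth} yields
\[
\prod_{i=1}^k(T_{Me_i}-1)u_N(x_N)=M^k\Big(\nabla_{e_1}\cdots\nabla_{e_k}u_N(x_N)+O(hN^{-k})\Big).
\]
By Lemma~\ref{lem:profile}, the left side converges to the corresponding difference of $G$ with step $h$, which equals $h^k(\p_{e_1}\cdots\p_{e_k}G(z)+O(h))$. Divide by $h^k$, let $N\to\infty$, and then let $h\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hex}]
Let $Y=\T-c_N$ and $y_0=o_N-c_N$. The set $Y$ depends only on the parity of $N$, it satisfies $Y=-Y$, and the central cells are $c_N\pm y_0$. If $N$ is odd, then $Y=\T$, and $q$ is minimized on $Y$ only at $y_0=0$. If $N$ is even, then $Y$ consists of the points $s+te^{i\pi/3}$ for which $s+t$ and $s-t$ are integers of opposite parity. In this case $q$ is minimized exactly when $s+t=0$ and $s-t=\pm1$, that is, at $\pm y_0$. As $q$ is positive definite, in both cases
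\begin{equation}\label{eq:gap}
q(y)-q(y_0)\gtrsim\|y-y_0\|^2\qquad\text{for }y\in Y\setminus\{y_0,-y_0\}.
\end{equation}

We first prove \eqref{eq:expansion}. Let $y_N=x_N-c_N=o(N)$, and define
\[
v_N(y)=N^2u_N(c_N+y)+\lambda q(y).
\]
Rotation by $\pi$ around $c_N$ preserves the game, so $v_N$ is even. By Proposition~\ref{prop:derivatives} with $z=0$ and by Lemma~\ref{lem:G}, there are $\delta_N\to0$ such that
\begin{equation}\label{eq:second}
|\nabla_e\nabla_{e'}v_N(y)|\le\delta_N\qquad\text{for all }e,e'\text{ and all }y\in Y\text{ with }\|y\|\le\|y_N\|+10 .
\end{equation}
Evenness gives $\nabla_ev_N(y_0)=-\nabla_ev_N(-y_0-e)$. The points $y_0$ and $-y_0-e$ are at most two steps apart, so \eqref{eq:second} implies $|\nabla_ev_N(y_0)|\le\delta_N$ for every $e$. Along a shortest path from $y_0$ to $y_N$, the $i$-th increment of $v_N$ is then at most $i\delta_N$ in absolute value. Hence $|v_N(y_N)-v_N(y_0)|\le\delta_N\|y_N-y_0\|^2$, which means that
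\[
\Big|N^2\big(u_N(x_N)-1\big)+\lambda\big(q(y_N)-q(y_0)\big)\Big|\le\delta_N\|y_N-y_0\|^2 .
\]
Together with \eqref{eq:gap}, this proves \eqref{eq:expansion} when $x_N$ is not central. When $x_N$ is central, both sides of \eqref{eq:expansion} equal $1$.

Now let $x_N$ be any sequence of maximizers of $I_N$, so that $u_N(x_N)\ge1$. By Lemma~\ref{lem:boundary}, the points $z_N(x_N)$ stay in a compact subset of $\Omega$. By Lemma~\ref{lem:profile}, each of their limit points $z$ satisfies $G(z)\ge1$, so $z=0$ by Lemma~\ref{lem:G}. Thus $|x_N-c_N|=o(N)$. By \eqref{eq:expansion} and \eqref{eq:gap}, $x_N$ is central for all large $N$. Finally, when there are two central cells, they have the same value of $I_N$ by symmetry.
\end{proof}

\section{The infrared bound}\label{sec:IR}

In this section we prove Theorems~\ref{thm:gradient} and~\ref{thm:IR}. We write $\tau=\tau_p$, $L=L(p)$, and $\rho(x)=\min\{\|x\|,L\}$.

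\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
The FKG inequality gives $p\,\tau(x+e)\le\tau(x)$ for all $x$ and $e$. This settles the case $\rho(x)<64k$. Otherwise, let $R$ be the power of $2$ in $(\rho(x)/8,\rho(x)/4]$, and condition on the colors outside $\Lambda_R(x)$.

For $y\in\Lambda_{R/2}$, we have $0\lr x+y$ if and only if $x+y$ is black and one of its neighbors is connected to $0$ in $\T\setminus\{x+y\}$. The indicator of the second event is a $1$-arm observable of the pattern of $\Lambda_R(x)\setminus\{x+y\}$, and this observable does not depend on $y$. It vanishes identically unless the outside colors connect $0$ to $\p\Lambda_{R+1}(x)$. By Proposition~\ref{prop:smooth},
\[
|\nabla^k\tau(x)|\lesssim R^{-k}\,\alpha_1^p(R)\;\P_p[0\lr\p\Lambda_{R+1}(x)].
\]
Suppose that $0\lr\p\Lambda_{R+1}(x)$, that $x\lr\p\Lambda_{2R}(x)$, and that a black circuit surrounds $x$ in $\Lambda_{2R}(x)\setminus\Lambda_{R+1}(x)$. Then $0\lr x$. By FKG, RSW, and \eqref{eq:doubling}, it follows that $\alpha_1^p(R)\,\P_p[0\lr\p\Lambda_{R+1}(x)]\lesssim\tau(x)$.
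\end{proof}

We record two standard bounds. If $0\lr x$, there are black arms in the disjoint hexagons of radius $\rho(x)/3$ around $0$ and $x$. If moreover $\|x\|\ge4L$, there is a black path from $\p\Lambda_L$ to $\p\Lambda_{\|x\|/2}$ which avoids both hexagons. By (A1), (A2), and (A4),
\begin{equation}\label{eq:tau}
\tau(x)\lesssim\alpha_1(\rho(x))^2e^{-c\|x\|/L}\qquad\text{for }x\ne0.
\end{equation}
By (A2), $\alpha_1(s)\lesssim(n/s)^{1/9}\alpha_1(n)$ for $1\le s\le n$. Summing \eqref{eq:tau} therefore gives
\begin{equation}\label{eq:sums}
\sum_{|x|\le20n}\tau(x)\lesssim n^2\alpha_1(n)^2\quad(1\le n\le L),\qquad\qquad
\sum_{x\in\T}\tau(x)\lesssim L^2\alpha_1(L)^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:IR}]
We start with the upper bound. If $\ell=L$, it is the second estimate in \eqref{eq:sums}. So assume that $\ell<L$, in which case $\ell\asymp|\xi|^{-1}$. Fix a smooth function $\chi:\C\to[0,1]$ with $\chi(z)=0$ for $|z|\le10$ and $\chi(z)=1$ for $|z|\ge20$. Let $g(x)=\chi(x/\ell)\tau(x)$. By \eqref{eq:sums},
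\[
|\wh\tau(\xi)-\wh g(\xi)|\lesssim\ell^2\alpha_1(\ell)^2 .
\]
Since $\xi$ is in the Brillouin zone, some neighbor $e$ of the origin satisfies $|\exp(i\xi\cdot e)-1|\gtrsim|\xi|$. Summing by parts three times gives $|\wh g(\xi)|\lesssim\ell^3\sum_x|\nabla_e^3g(x)|$.

The function $\nabla_e^3g$ vanishes for $|x|\le7\ell$. We expand it by the discrete Leibniz rule. A difference of order $i\ge1$ of $\chi(\cdot/\ell)$ is $O(\ell^{-i})$, and terms containing such a difference occur only for $|x|\le23\ell$, where $\rho(x)\asymp\ell$. Theorem~\ref{thm:gradient} therefore shows that $|\nabla_e^3g(x)|\lesssim\rho(x)^{-3}\tau(x)$ for $|x|>7\ell$. For these $x$ we have $\alpha_1(\rho(x))\le\alpha_1(\ell)$. By \eqref{eq:tau},
\[
\sum_x|\nabla_e^3g(x)|\lesssim\alpha_1(\ell)^2\Big(\sum_{\|x\|\ge\ell}\|x\|^{-3}+L^{-3}\sum_{x}e^{-c\|x\|/L}\Big)\lesssim\frac{\alpha_1(\ell)^2}{\ell}.
\]
This proves the upper bound.

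For the lower bound, let $\cC$ be the black cluster of the origin, which has finite mean size. For each $y\in\T$, translation by $-y$ gives
\[
\E_p\Big[\frac{1}{|\cC|}\sum_{x\in\cC}e^{i\xi\cdot(x-y)};\ y\in\cC\Big]
=\E_p\Big[\frac{1}{|\cC|}\sum_{x\in\cC}e^{i\xi\cdot x};\ -y\in\cC\Big].
\]
Summing over $y$, we obtain
\[
\wh\tau(\xi)=\E_p\Big[\frac1{|\cC|}\Big|\sum_{x\in\cC}e^{i\xi\cdot x}\Big|^2;\ \cC\ne\emptyset\Big]
\ge\frac14\,\E_p\big[|\cC|;\ \cC\subset\Lambda_{\ell-1}\big],
\]
because $\cos(\xi\cdot x)\ge\cos1\ge1/2$ on $\Lambda_{\ell-1}$. If $\ell<100$, the event $\cC=\{0\}$ gives the required bound. Otherwise, let $x\in\Lambda_{\ell/8}$. Consider the event that both $0$ and $x$ are connected to $\p\Lambda_{\ell/2}$ and that a black circuit surrounds the origin in $\Lambda_{\ell/2}\setminus\Lambda_{\ell/4}$. By FKG and (A1), it has probability $\gtrsim\alpha_1(\ell)^2$. Independently, a white circuit surrounds the origin in $\Lambda_{\ell-1}\setminus\Lambda_{\ell/2}$ with probability $\gtrsim1$. When both events occur, $x\in\cC\subset\Lambda_{\ell-1}$. Summing over $x$ proves the lower bound.

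Finally, $\ell^2\alpha_1(\ell)^2\le\ell^2\lesssim|\xi|^{-2}$, which gives the infrared bound for $p\in[1/4,1/2)$. For $p<1/4$ it follows from $\wh\tau_p(\xi)\le\sum_x\tau_{1/4}(x)<\infty$.
\end{proof}

\end{document}
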